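\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Generalized SQG equations: solvability and blow-up]{Sharp local solvability and finite-time blow-up for generalized SQG equations with singular velocities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper treats the inviscid generalized surface quasi-geostrophic equation on the plane, with velocity $u=\nabla^\perp\Lambda^{\beta-2}\theta$ and $1<\beta<2$. We prove local well-posedness in a space that requires no decay and contains both the critical Besov space $B^{1+\beta}_{2,1}$ and the H\"older spaces $C^s$ with $s>2\beta-1$. H\"older data lose $\beta-1$ derivatives. This loss is optimal, and so is the threshold $2\beta-1$ for solutions with Lipschitz velocity. We also show that local existence fails in the borderline space $H^{1+\beta}$. Finally, for every $\beta\in(1,2)$ we construct a compactly supported datum in $B^{1+\beta}_{2,1}$ whose solution blows up in finite time, with no force and no boundary.
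\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Cauchy problem on $\R^2$ for the generalized surface quasi-geostrophic (SQG) equation
\begin{equation}\label{gsqg}
\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=\cU\theta:=\nabla^\perp\Lambda^{\beta-2}\theta,\qquad \theta(0)=\theta_0,
\end{equation}
where $\nabla^\perp=(-\partial_2,\partial_1)$ and $\Lambda=(-\Delta)^{1/2}$. Throughout,
$$
1<\beta<2,\qquad \mu=2-\beta,
$$
so that $u$ is $\beta-1$ derivatives rougher than $\theta$. The values $\beta=0$ and $\beta=1$ would give the Euler and SQG equations, and the sign of $u$ can be reversed by replacing $\theta$ with $-\theta$. The kernel of $\cU$ is integrable at infinity, so $\cU$ acts on bounded Lipschitz functions. By a \emph{solution} on $[0,T]$ we mean a bounded Lipschitz function on $[0,T]\times\R^2$ that satisfies (\ref{gsqg}) almost everywhere.

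Chae, Constantin, C\'ordoba, Gancedo and Wu \cite[Theorem 1.1]{CCCGW} proved that each $\theta_0\in H^m$, $m\ge4$, has a unique solution in $C([0,T];H^m)$, with $T$ depending on $\|\theta_0\|_{H^m}$. Hu, Kukavica and Ziane \cite{HKZ} lowered the requirement to $m>1+\beta$. Jolly, Kumar and Martinez \cite[Remark 1.1]{JKM} observed that well-posedness persists in $B^{1+\beta}_{2,1}$ and asked about $L^p$-based Besov spaces. In the other direction, (\ref{gsqg}) is ill-posed in $H^m$ for $\beta+\frac12<m<1+\beta$ \cite{CLM} and in the H\"older spaces of order greater than $\beta$ \cite{CM2}. Our aim is to enlarge the class of admissible data, to locate its limits, and to decide whether the solutions can break down.

There are four main results. To state them, fix a smooth radial function $0\le\chi\le1$, equal to $1$ on the unit disc and supported in the disc of radius $2$. Let $S_j=\chi(2^{-j}D)$ for $j\ge0$, $S_j=0$ for $j<0$, and $\Delta_j=S_j-S_{j-1}$. We measure the $j$-th block in $L^2$ on discs of radius $\ell_j=2^{-\mu j}$:
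$$
\|f\|_{(j)}=\sup_{y\in\R^2}\|f\|_{L^2(B(y,\ell_j))},\qquad \|f\|_{X^s}=\sum_{j\ge0}2^{js}\|\Delta_jf\|_{(j)}.
$$
Then $B^s_{2,1}\subset X^s\subset B^{s-1}_{\infty,1}$. The first result extends the local theory to this scale.

\begin{thm}\label{main}
Let $s\ge1+\beta$ and $\theta_0\in X^s$. Then (\ref{gsqg}) has a solution $\theta\in C([0,T];X^s)$ with $T\ge c_\beta\|\theta_0\|_{X^{1+\beta}}^{-1}$. It is the only bounded Lipschitz solution, it depends continuously on $\theta_0$ in $X^s$, and it continues in $X^s$ as long as $\int_0^t\|\theta\|_{B^\beta_{\infty,1}}$ stays finite.
\end{thm}

\begin{cor}\label{cor}
Let $2\le p\le\infty$ and
$$
s_p=2\beta-1+\frac{2(2-\beta)}p .
$$
Every $\theta_0\in B^{s_p}_{p,1}$ has a unique local solution, and $\nabla\theta$, $\nabla u$ are bounded and continuous. If $\theta_0\in B^s_{p,\infty}$ with $s>s_p$, then $\theta\in L^\infty(0,T;B^{\beta+s-s_p}_{\infty,\infty})$.
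\end{cor}

Here $s_2=1+\beta$, and $s_p$ decreases to $s_\infty=2\beta-1$. In particular, H\"older data of order $s>2\beta-1$ have unique classical solutions, of order $s-(\beta-1)$, in spite of \cite{CM2}. Non-decaying data were treated earlier for the SQG equation and its less singular relatives \cite{ACEK,Ra}.

The radius $\ell_j$ is the distance that a wave of frequency $2^j$ travels relative to the fluid in unit time. At this scale the cancellation found in \cite{CCCGW} survives a cutoff that moves with the flow. Spaces built on frequency-dependent cubes were used for quasilinear Schr\"odinger equations in \cite{MMT}, and H\"older data were reached through uniformly local $L^2$ estimates for water waves in \cite{ABZ}.

The second result says that no exponent in Corollary \ref{cor} can be improved.

\begin{thm}\label{sharp}
Let $2\le p\le\infty$ and $1\le q\le\infty$.
\begin{enumerate}
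\item[(a)] If $s<s_p$, or if $s=s_p$ and $q>1$, there are arbitrarily small $\theta_0\in B^s_{p,q}$ that have no solution with $\nabla u\in L^\infty([0,T]\times\R^2)$, for any $T>0$.
\item[(b)] If $s\ge s_p$ and $r>\beta+s-s_p$, there are arbitrarily small $\theta_0\in B^s_{p,1}$ whose solution is not in $L^\infty(0,T;B^r_{\infty,\infty})$ for any $T>0$.
\end{enumerate}
\end{thm}

By (b), the flow preserves no space $B^s_{p,q}$ with $p>2$ and $s>\beta+2/p$. The proof lets a wave focus on a radial background; dispersion on such backgrounds is also the mechanism in \cite{CM2}. Part (a) does not exclude solutions for which $\|\nabla u\|_{L^\infty}$ is only integrable in time.

The third result settles the endpoint of the Sobolev scale.

\begin{thm}\label{crit}
For all $\delta,T>0$ there is a smooth solution on $[0,T]$ with $\theta_0\in C_c^\infty$, $\|\theta_0\|_{H^{1+\beta}}<\delta$ and $\|\theta(T)\|_{H^{1+\beta}}>1/\delta$. There are also arbitrarily small $\theta_0\in H^{1+\beta}$ that have no solution in $L^\infty(0,T;H^{1+\beta})$, for any $T>0$.
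\end{thm}

The borderline results known to us concern $\beta\le1$ \cite{BL,CM1,JK}. We follow the strategy of Bourgain and Li \cite{BL}, which is to create a large deformation and then add a short wave.

The last result shows that the lifespan in Theorem \ref{main} can be finite.

\begin{thm}\label{blow}
There are $T<\infty$ and a compactly supported $\theta_0\in B^{1+\beta}_{2,1}$, smooth away from one point, whose unique solution belongs to $C([0,T);B^{1+\beta}_{2,1})$ and satisfies
$$
\int_0^T\|\nabla u(t)\|_{L^\infty}\,dt=\infty .
$$
\end{thm}

The closest earlier result is due to C\'ordoba, Dom\'inguez, Lucas-Manch\'on and Mart\'inez-Zoroa \cite{CDLM}. They obtain blow-up from smooth data with the help of a force in $L^1_tH^s$, for $s$ slightly above $1+\beta$. For smaller $\beta$, singularities are known in the presence of a boundary \cite{KRYZ,Z}. To our knowledge, Theorem \ref{blow} is the first blow-up result for finite-energy classical solutions of the unforced equation (\ref{gsqg}) in a space where it is locally well-posed. Our datum has only critical regularity, and we do not settle the unforced problem in $H^s$ with $s>1+\beta$.

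The datum is a sum of nested layers. The strain of the earlier layers draws each new layer into a filament, and a small seed on the filament grows by a shear instability. The seed is timed to increase the strain just before time $T$, while it is still in the linear regime. A cascade of filament instabilities was observed numerically for SQG by Scott and Dritschel \cite{SD}. Layered constructions of singularities go back to \cite{CMZ}. Passing from one exact solution to the next by changing only the datum is also the scheme of the unforced constructions for the Euler equations (due to OpenAI, see \cite{Zh1}) and for the porous media equation \cite{Da,Zh2}. To follow the instability we use analytic norms adapted to its growth rate, in the spirit of \cite{HN}.

\section{Local solutions}\label{sec2}

In this section we prove Theorem \ref{main} and Corollary \ref{cor}. Write $f_j=\Delta_jf$. With $K=c\nabla^\perp|z|^{-\beta}$ for a suitable $c>0$,
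\begin{equation}\label{ker}
\cU f(x)=\int K(z)\big(f(x-z)-f(x)\big)\,dz .
\end{equation}
If $\|\cdot\|$ is an $L^p$ norm or one of the norms $\|\cdot\|_{(j)}$, splitting the integral at $|z|=\|f\|/\|\nabla f\|$ gives
\begin{equation}\label{ker2}
\int|K(z)|\,\|f(\cdot-z)-f\|\,dz\le C\|f\|^{\mu}\|\nabla f\|^{1-\mu}.
\end{equation}
Hence $\|\cU f_j\|\le C2^{j(\beta-1)}\|f_j\|$, and for the $L^\infty$ norm the left side of (\ref{ker2}) is at most $C\|f\|_{B^{\beta-1}_{\infty,1}}$. Convolution with an $L^1$ function is bounded in $\|\cdot\|_{(j)}$. Covering the plane by discs, and using $\ell_j\ge2^{-j}$, we also have
\begin{equation}\label{bern}
\|f\|_{(j)}\le C(1+\ell_j/\ell_k)\|f\|_{(k)},\qquad \|f_j\|_{L^\infty}\le C2^j\|f_j\|_{(j)}.
\end{equation}

If $k$ is an odd kernel and $w$ is real, then
$$
\int w\,g\cdot(k*w)=\frac12\iint k(z)\cdot\big(g(x)-g(x-z)\big)w(x)w(x-z)\,dx\,dz .
$$
Suppose that $g$ is supported in a disc of radius $C\ell_j$. For fixed $z$ the integrand is supported in two such discs, so
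\begin{equation}\label{sym}
\Big|\int w\,g\cdot(k*w)\Big|\le C\|w\|_{(j)}^2\int|k(z)|\,\|g(\cdot-z)-g\|_{L^\infty}\,dz .
\end{equation}
Without the support condition the same holds with $\|w\|_{L^2}$. By truncating $K$, we may take $k*w=\cU w$.

The main estimate concerns the linearized equation. Set
$$
Q(f,g)=\nabla\cdot(g\,\cU f+f\,\cU g)=\cU f\cdot\nabla g+\cU g\cdot\nabla f .
$$

\begin{prop}\label{lin}
Let $r\ge\beta$, $\theta\in L^\infty_tX^{r+1}$, $v\in L^\infty_tX^r$, $f\in L^1_tX^r$ and $\partial_tv+Q(\theta,v)=f$. Put $a=\|\theta\|_{B^\beta_{\infty,1}}$. If $\int_{t_0}^ta\le1$, then
$$
\|v(t)\|_{X^r}\le C\|v(t_0)\|_{X^r}+C\int_{t_0}^t\Big(a\|v\|_{X^r}+\|v\|_{B^{\beta-1}_{\infty,1}}\|\theta\|_{X^{r+1}}+\|f\|_{X^r}\Big).
$$
The same is true in the scales $B^r_{2,1}$ and $H^r$.
\end{prop}

\begin{proof}
Fix $j$ and let $\Theta=S_{j-4}\theta$. Then
\begin{equation}\label{coef}
\|\nabla\cU\Theta\|_{L^\infty}+\|\nabla\Theta\|_{L^\infty}+\ell_j\|\nabla^2\Theta\|_{L^\infty}\le Ca .
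\end{equation}
Bony's decomposition gives $\Delta_jQ(\theta,v)=Q(\Theta,v_j)+I_1+I_2+I_3$, where
\begin{align*}
I_1&=\sum_{|k-j|\le2}\big([\Delta_j,\cU\Theta]\cdot\nabla v_k+[\Delta_j,\nabla\Theta]\cdot\cU v_k\big),\qquad
I_2=\sum_{|k-j|\le2}\Delta_jQ(\theta_k,S_{k-4}v),\\
I_3&=\sum_{|k-j|\le2}\Delta_jQ(S_{k-4}\theta-\Theta,v_k)+\sum_{k\ge j-5,\ |k'-k|\le3}\Delta_jQ(\theta_{k'},v_k).
\end{align*}
Since $\|[\Delta_j,g]h\|_{(j)}\le C2^{-j}\|\nabla g\|_{L^\infty}\|h\|_{(j)}$, (\ref{coef}) yields
$$
\|I_1\|_{(j)}\le Ca\sum_{|k-j|\le2}\|v_k\|_{(k)}.
$$
Placing the factor that contains $v$ in $L^\infty$, we get
$$
\|I_2\|_{(j)}\le C\|v\|_{B^{\beta-1}_{\infty,1}}\sum_{|k-j|\le2}2^k\|\theta_k\|_{(k)}.
$$
In $I_3$ the two factors have comparable frequencies. The divergence form of $Q$ and (\ref{bern}) give
$$
\|I_3\|_{(j)}\le Ca\sum_{k\ge j-5}2^{j-k}\|v_k\|_{(j)}\le Ca\sum_{k\ge j-5}2^{-(k-j)(\beta-1)}\|v_k\|_{(k)}.
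$$

Now $w=v_j$ solves $\partial_tw+\cU\Theta\cdot\nabla w+\cU w\cdot\nabla\Theta=F$, with $F=f_j-I_1-I_2-I_3$. We claim that
\begin{equation}\label{block}
\|w(t)\|_{(j)}\le C\|w(t_0)\|_{(j)}+C\int_{t_0}^t\big(a\|w\|_{(j)}+\|F\|_{(j)}\big).
\end{equation}
This is trivial for $j\le3$, where $\Theta=0$. For $j\ge4$ we have $\cU w=k*w$ with $k$ odd and $\int|z||k(z)|\,dz\le C\ell_j$. Fix $y\in\R^2$ and $t_1\in[t_0,t]$. Let $\varphi$ be transported by $\cU\Theta$, with $\varphi(t_1,x)=\chi((x-y)/\ell_j)$. By (\ref{coef}), at each time $\varphi$ is supported in a disc of radius $C\ell_j$, and $\|\nabla(\varphi\nabla\Theta)\|_{L^\infty}\le Ca/\ell_j$. Thus (\ref{sym}) with $g=\varphi\nabla\Theta$ gives
$$
\frac12\frac d{dt}\int\varphi w^2=-\int w\,g\cdot\cU w+\int\varphi wF\le C\|w\|_{(j)}\big(a\|w\|_{(j)}+\|F\|_{(j)}\big).
$$
Integrate up to $t_1$, take the supremum over $y$ and $t_1$, and divide by $\sup_{[t_0,t]}\|w\|_{(j)}$. This proves (\ref{block}). Multiplying by $2^{jr}$ and summing in $j$ gives the result. For the other two scales, use the $L^2$ norm and $\varphi=1$, and sum in $\ell^1$ or $\ell^2$.
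\end{proof}

We draw two consequences by Gronwall's inequality, after dividing the time interval into pieces on which $\int a\le1$. First, let $\theta\in L^\infty_tX^s$ be a solution, with $s\ge1+\beta$. Apply the proposition to $v=\partial_i\theta$, and use $\partial_t\Delta_0\theta=-\nabla\cdot\Delta_0(u\theta)$ for the lowest block. This gives
\begin{equation}\label{tame}
\|\theta(t)\|_{X^s}\le C\|\theta(0)\|_{X^s}\exp\Big(C\int_0^t\|\theta\|_{B^\beta_{\infty,1}}\Big),
\end{equation}
and likewise in $B^s_{2,1}$ and $H^s$. Second, let $\partial_t\bar\theta+\cU\bar\theta\cdot\nabla\bar\theta=f$. Then $v=\bar\theta-\theta$ solves $\partial_tv+Q(\frac12(\theta+\bar\theta),v)=f$. If $\theta$ and $\bar\theta$ are bounded by $M$ in $X^{1+\beta}$, the case $r=\beta$ gives
\begin{equation}\label{diff}
\|v(t)\|_{X^\beta}\le Ce^{CMt}\Big(\|v(0)\|_{X^\beta}+\int_0^t\|f\|_{X^\beta}\Big).
\end{equation}

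\begin{proof}[Proof of Theorem \ref{main}]
We begin with uniqueness. Let $\theta\in L^\infty_tX^{1+\beta}$ and $\tilde\theta$ be solutions with the same datum. Then $v=\tilde\theta-\theta$ solves $\partial_tv+\tilde u\cdot\nabla v+\cU v\cdot\nabla\theta=0$. Multiplying by $\chi(\cdot-y)v$ and using (\ref{sym}) with $j=0$, we find
$$
\|v(t)\|_{(0)}^2\le C\int_0^t\big(\|\tilde u\|_{L^\infty}+\|\theta\|_{B^\beta_{\infty,1}}\big)\|v\|_{(0)}^2 .
$$
Hence $v=0$.

For existence, take a real Schwartz function $\rho$ with $\rho(0)=1$ and spectrum in $|\xi|\le1/4$. The data $\rho(\cdot/n)S_n\theta_0$ are Schwartz functions and converge locally uniformly to $\theta_0$. Multiplication by $\rho(\cdot/n)$ moves a dyadic block by at most two places, so their norms in $X^{1+\beta}$ and $X^s$ are at most $C$ times those of $\theta_0$. By \cite[Theorem 1.1]{CCCGW} they have solutions in $H^m$, where $m>\max(s,4)$ is an integer, and these last as long as the $H^m$ norm is bounded. By (\ref{tame}), $Y=\int_0^t\|\theta\|_{B^\beta_{\infty,1}}$ satisfies $Y'\le C\|\theta_0\|_{X^{1+\beta}}e^{CY}$ for each of them. So $Y\le1$ up to $T=c_\beta\|\theta_0\|^{-1}_{X^{1+\beta}}$. By (\ref{tame}) again, these solutions exist on $[0,T]$ and are uniformly bounded in $X^s$.

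A sequence of solutions that is bounded in $L^\infty_tW^{1,\infty}$ is also uniformly Lipschitz in time. By the Arzel\`a--Ascoli theorem and dominated convergence in (\ref{ker}), a subsequence converges locally uniformly to a solution. We obtain a solution $\theta\in L^\infty(0,T;X^s)$.

For the continuity statements we argue as Bona and Smith \cite{BS}. After decreasing $c_\beta$, the solutions $\theta^{j}$ with data $S_j\theta_0$ also exist on $[0,T]$. By (\ref{tame}) and (\ref{diff}),
\begin{equation}\label{env}
\begin{split}
2^{js}\|\Delta_j\theta(t)\|_{(j)}&\le2^{-j}\|\theta^j(t)\|_{X^{s+1}}+2^{j(s-\beta)}\|\theta(t)-\theta^j(t)\|_{X^\beta}\\
&\le C\sum_k2^{-|j-k|}2^{ks}\|\Delta_k\theta_0\|_{(k)} .
\end{split}
\end{equation}
So the high frequencies of $\theta$ are small in $X^s$, uniformly in $t$ and uniformly over compact sets of data. Each block is Lipschitz in time and, by (\ref{diff}), Lipschitz in the datum. This proves both continuity statements. The continuation criterion follows from (\ref{tame}).
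\end{proof}

The same proof works in $B^s_{2,1}$ and gives the same continuation criterion. So a solution with datum in $B^{1+\beta}_{2,1}$ is continuous in that space throughout its lifespan in $X^{1+\beta}$.

\begin{proof}[Proof of Corollary \ref{cor}]
By H\"older's inequality, $\|f\|_{(j)}\le C2^{-j\mu(1-2/p)}\|f\|_{L^p}$, and $s_p=1+\beta-\mu(1-2/p)$. Hence $B^{s_p}_{p,1}\subset X^{1+\beta}$. The proof of (\ref{env}) only requires $\theta_0\in X^{1+\beta}$. Using it with the index $1+\beta+s-s_p$, and then (\ref{bern}), gives the last assertion.
\end{proof}

All of our examples rest on the next lemma.

\begin{lemma}\label{stab}
Let $\bar\theta\in C([0,T];X^{2+\beta})$ satisfy
$$
\sup_t\|\bar\theta\|_{X^{1+\beta}}\le M,\qquad \sup_t\|\bar\theta\|_{X^{2+\beta}}\le D,\qquad\int_0^T\|\partial_t\bar\theta+\cU\bar\theta\cdot\nabla\bar\theta\|_{X^\beta}\le E .
$$
There is $C_1=C_1(M,T)$ such that, if $C_1\sqrt{DE}<1$, the solution $\theta$ with datum $\bar\theta(0)$ belongs to $C([0,T];X^{2+\beta})$ and
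$$
\sup_t\|\theta-\bar\theta\|_{X^\beta}\le C_1E,\qquad\sup_t\|\theta-\bar\theta\|_{X^{1+\beta}}\le C_1\sqrt{DE}.
$$
\end{lemma}

\begin{proof}
As long as $\|\theta\|_{X^{1+\beta}}\le M+1$, both bounds follow from (\ref{tame}), (\ref{diff}) and $\|v\|_{X^{1+\beta}}^2\le\|v\|_{X^\beta}\|v\|_{X^{2+\beta}}$. The second bound keeps the norm strictly below $M+1$, so the solution continues to time $T$.
\end{proof}

\section{Optimality of the exponents}

Here we prove Theorem \ref{sharp}. The first lemma converts norm inflation into non-existence by placing data far apart, as in \cite{BL,CM2}.

\begin{lemma}\label{glue}
Let $Y$ be a Besov space, and let $\mathcal N(f)$ be $\|\nabla\cU f\|_{L^\infty}$, $\|f\|_{B^r_{\infty,\infty}}$ or $\|f\|_{H^{1+\beta}}$. Suppose that for each $n$ there are solutions in $C([0,1/n];X^{1+\beta})$ with $\mathcal N(\theta(1/n))>n$, whose data are Schwartz functions of arbitrarily small norm in $Y$. Then there are arbitrarily small $\theta_0\in Y$ for which no solution, on any interval $[0,T]$, has $\mathcal N(\theta(t))$ essentially bounded.
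\end{lemma}

\begin{proof}
Let $F_n$ be the set of data of the solutions on $[0,1/n]$ that satisfy $\|\theta(t)\|_{W^{1,\infty}}+\mathcal N(\theta(t))\le n$ for all $t$. On bounded subsets of $W^{1,\infty}$, $\mathcal N$ is lower semicontinuous under locally uniform convergence. So an essential bound holds at every time, and the compactness argument of Section \ref{sec2} shows that $F_n$ is closed under locally uniform convergence. It is also translation invariant.

By uniqueness there are Schwartz functions $g_n\notin F_n$ with $\|g_n\|_Y<2^{-n}\delta$. Since $F_n$ is closed, we may cut off and assume $g_n\in C_c^\infty$. For the same reason there is $R_n\ge1$ such that $g_n$ is supported in $B(0,R_n)$ and no element of $F_n$ agrees with $g_n$ on that disc. Choose disjoint discs $B(x_n,R_n)$. Then $\theta_0=\sum_ng_n(\cdot-x_n)$ belongs to no $F_n$.
\end{proof}

\begin{lemma}\label{radial}
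For each $N$ there is a radial $\Theta\in C_c^\infty$ such that $\nabla\Theta=x$ for $|x|\le2$ and $\cU\Theta=O(|x-e|^N)$ near $e=(1,0)$.
\end{lemma}

\begin{proof}
Start from a radial cutoff of $|x|^2/2$. It suffices to show that the radial derivatives of $|\cdot|^{-\beta}*g$ of orders $1,\dots,N$ at $r=1$ can be prescribed by a radial $g\in C_c^\infty(\{|x|>3\})$. If not, a nonzero functional $\sum_{k=1}^Nc_k\partial_r^k|_{r=1}$ annihilates
$$
\int_0^{2\pi}|r-\rho e^{i\alpha}|^{-\beta}d\alpha=2\pi\rho^{-\beta}\sum_{n\ge0}\binom{-\beta/2}{n}^2\Big(\frac r\rho\Big)^{2n}
$$
for all $\rho>3$. It then annihilates every $r^{2n}$. But its value on $r^{2n}$ is a nonzero polynomial in $n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Take $\Theta$ from Lemma \ref{radial} with $\mu(N-3)\ge2$. Being radial, it is a steady solution. The Hessian of $\eta_2|\eta|^{-\mu}$ has determinant $-\mu^2$ at $\pm e$. Let $\hat\phi\ge0$ be smooth, even and supported in small discs around $\pm e$, with $\Lambda^\beta\phi(0)=1$. Writing $R_\alpha$ for the rotation by $\alpha$, define $V^\lambda(\tau)$ for $|\tau|\le1$ by
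$$
V^\lambda(0,x)=\lambda^{-\beta}\phi(\lambda(x-e)),\qquad\widehat{V^\lambda}(\tau,\xi)=\widehat{V^\lambda}(0,R_{\tau|\xi|^{-\mu}}\xi).
$$
The angular derivative commutes with the Fourier transform, so $\partial_\tau V^\lambda+x\cdot\cU V^\lambda=0$. Also $\|V^\lambda\|_{L^2}=C\lambda^{-1-\beta}$.

Put $\xi=\lambda\eta$ and $h=\tau\lambda^{-\mu}$. The inversion integral for $V^\lambda$ has the phase $\lambda(x-e)\cdot\eta+\lambda h\Phi_h(\eta)$, where
$$
\Phi_h(\eta)=h^{-1}e\cdot(\eta-R_{h|\eta|^{-\mu}}\eta)
$$
converges smoothly to $\eta_2|\eta|^{-\mu}$ as $h\to0$. For large $\lambda$, stationary and non-stationary phase give
\begin{equation}\label{disp}
|V^\lambda|\le\frac{C\lambda^{-\beta}}{1+|\tau|\lambda^{\beta-1}},\qquad |V^\lambda|\le\frac{C_m\lambda^{-\beta}}{(\lambda|x-e|)^{m}}\quad\text{if }|x-e|\ge C\lambda^{-\mu}.
\end{equation}
The same bounds hold after applying $\lambda^{1-\beta}\cU$ or powers of $\lambda^{-1}\nabla$. Interpolation with the $L^2$ norm yields
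\begin{equation}\label{lp}
\|V^\lambda(\tau)\|_{L^p}\le C|\tau|^{-1}\lambda^{-s_p}.
\end{equation}

Fix $\epsilon,T\in(0,1]$ and an integer $n$. For $0<A\le1$ set
$$
\bar\theta=\epsilon\Theta+W,\qquad W(t)=A\sum_{k=1}^nV^{2^k\lambda}(\epsilon(t-T)).
$$
The residual of $\bar\theta$ is
$$
\epsilon\,\cU\Theta\cdot\nabla W+\epsilon\,\cU W\cdot(\nabla\Theta-x)+\cU W\cdot\nabla W .
$$
We estimate the first two terms in $H^2\subset X^\beta$. Outside the disc $|x-e|\le C\lambda^{-\mu}$ they are $O(A\lambda^{-m})$ for all $m$. Inside it the second vanishes, and the first is $O(\lambda^{-\mu(N-2)}\|W\|_{H^3})=O(A\lambda^{-2})$. The last term has frequencies $O(\lambda)$, so its norm in $X^\beta$ is at most
$$
C\lambda^\beta\|\cU W\|_{L^\infty}\|\nabla W\|_{L^2}\le CA^2\lambda^{-1}\big(1+\epsilon|t-T|\lambda^{\beta-1}\big)^{-1}.
$$
Thus, as $\lambda\to\infty$, Lemma \ref{stab} applies with $M=O(1)$, $D=O(\lambda)$ and $E=o(A/\lambda)$. The solution with datum $\bar\theta(0)$ exists on $[0,T]$, and
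\begin{equation}\label{close}
\|\theta-\bar\theta\|_{X^{1+\beta}}=o(1),\qquad\|\theta-\bar\theta\|_{X^\beta}=o(A/\lambda).
\end{equation}

For (a) it is enough, by embedding, to treat $s=s_p$ and $q>1$. Given $J$, take $n\ge J$ and $A=J/n$. By (\ref{lp}),
$$
\|\theta_0\|_{B^{s_p}_{p,q}}\le C\epsilon+C(\epsilon T)^{-1}Jn^{1/q-1},
$$
with $C$ independent of $n$. This is small if $\epsilon$ is small and then $n$ is large. On the other hand, $\nabla^\perp\cdot u(T,e)=-J+o(1)$ by (\ref{close}).

For (b) take $n=1$ and $A=\lambda^{-\nu}$ with $s-s_p<\nu<r-\beta$. Then $\|\theta_0\|_{B^s_{p,1}}\le C\epsilon+o(1)$. For some $j$ with $2^j\sim\lambda$ we have $\|\Delta_jW(T)\|_{L^\infty}\ge cA\lambda^{-\beta}$. By (\ref{close}) and (\ref{bern}), $\|\Delta_j(\theta-W)(T)\|_{L^\infty}=o(A\lambda^{-\beta})$. So $\|\theta(T)\|_{B^r_{\infty,\infty}}\to\infty$. In both cases Lemma \ref{glue} completes the proof.
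\end{proof}

\section{The borderline Sobolev space}\label{sec4}

The proof of Theorem \ref{crit} uses two lemmas that are needed again in Section \ref{sec5}.

Let $\cO$ be the class of functions that are odd in $x_2$ and whose gradient vanishes on the axis $x_2=0$. Call a solution \emph{admissible} if its datum is in $C_c^\infty\cap\cO$ and it belongs to $C([0,T];X^s)$ for every $s$. By uniqueness and transport it stays in $\cO$. The axis is invariant under the flow, and along a particle trajectory $z(t)$ on the axis,
$$
\nabla u(t,z(t))=\operatorname{diag}(b'(t),-b'(t)),\qquad b(0)=0 .
$$
We call $b$ the \emph{stretching} along $z$. Put
$$
A(t)=\operatorname{diag}(e^{b(t)},e^{-b(t)}),\qquad\cU_t=\nabla^\perp|A(t)^{-1}D|^{-\mu},\qquad h_\lambda=\lambda^{-\beta}h(\lambda\,\cdot).
$$
By interpolation between $L^2$ and $H^m$,
\begin{equation}\label{scale}
\|h_\lambda\|_{X^s}\le\|h_\lambda\|_{B^s_{2,1}}\le C\lambda^{s-1-\beta}\|h\|_{H^m}\qquad(0<s<m,\ \lambda\ge1).
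\end{equation}
The first lemma says that, in the coordinates $y=\lambda A^{-1}(x-z)$, a very small layer placed at $z$ obeys
\begin{equation}\label{inner}
\partial_tW+\cU_tW\cdot\nabla W=0 .
\end{equation}

\begin{lemma}\label{insert}
Let $\theta$ be admissible, with $z$ and $b$ as above. Let $W\in C^1([0,T];H^m)$ for all $m$ be supported in a fixed disc, with $W(0)\in\cO$. Put $w=W\circ A^{-1}$ and
$$
D=\sup_t\|W\|_{H^4},\qquad E=\int_0^T\|\partial_tW+\cU_tW\cdot\nabla W\|_{H^2}.
$$
Suppose that $\|\theta\|_{X^{1+\beta}}$, $|b|$ and $D$ are at most $M$. There is $C_2=C_2(M,T)$ with the following property. If $C_2\sqrt{DE}<1$, then for all large $\lambda$ there is an admissible solution $\tilde\theta=\theta+w_\lambda(\cdot-z)+v$ on $[0,T]$ with $v(0)=0$ and
$$
\sup_t\|v\|_{X^{1+\beta}}\le C_2\sqrt{DE}+o(1),\qquad\lambda\sup_t\|\cU v\|_{L^\infty}\le C_2E+o(1)\qquad(\lambda\to\infty).
$$
\end{lemma}

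\begin{proof}
The residual of $\theta+w_\lambda(\cdot-z)$ is $h_\lambda(\cdot-z)$, where
\begin{align*}
h={}&(\partial_tW+\cU_tW\cdot\nabla W)\circ A^{-1}+\big[\lambda(u(z+x/\lambda)-u(z))-\nabla u(z)x\big]\cdot\nabla w\\
&+\lambda^{\beta-1}\cU w\cdot\nabla\theta(z+x/\lambda).
\end{align*}
The second term is $O(1/\lambda)$ in $H^2$. In the third, $|\nabla\theta(z+x/\lambda)|\le C|x|/\lambda$, while $\cU w$ and its derivatives are $O((1+|x|)^{-1-\beta})$. Since $\beta>1$, this term is $O(\lambda^{-\mu})$ in $H^2$. By (\ref{scale}), Lemma \ref{stab} applies with $\lambda(CD+o(1))$ and $\lambda^{-1}(CE+o(1))$ in place of $D$ and $E$.
\end{proof}

\begin{lemma}\label{presc}
Let $b_*\in C^2[0,T]$ with $b_*(0)=0$ and $b_*'>0$. There are admissible solutions on $[0,T]$, odd in $x_1$, with $\|\theta_0\|_{H^{1+\beta}}$ arbitrarily small and with stretching at the origin arbitrarily close to $b_*$ in $C^1$.
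\end{lemma}

\begin{proof}
Let $g\in C_c^\infty$ be odd in each variable and supported away from the axes. By (\ref{ker}), $\partial_1(\cU(g\circ A^{-1}))_1(0)=\Gamma_g(b)$, where
$$
\Gamma_g(b)=-C\int\frac{y_1y_2\,g(y)\,dy}{(e^{2b}y_1^2+e^{-2b}y_2^2)^{2+\beta/2}}.
$$
By concentrating $g$ at four points we approximate any translate of $(\cosh2b)^{-2-\beta/2}$. A compactly supported measure that annihilates all these translates is zero, since its Fourier transform is entire and vanishes near the origin. So the functions $\Gamma_g$ are dense in $C[-B,B]$ for every $B$.

Let $b^\alpha=\alpha t$ for $0\le\alpha\le1$, and $b^\alpha=(2-\alpha)t+(\alpha-1)b_*$ for $1\le\alpha\le2$. Then
\begin{equation}\label{homot}
\partial_\alpha\partial_tb^\alpha=\Phi(\alpha,b^\alpha),
\end{equation}
where $\Phi=1$ for $\alpha<1$. On $[1,2]\times\R$ we can take $\Phi$ bounded and Lipschitz, because $\partial_tb^\alpha$ is bounded below there. Let $B=1+\max b^\alpha$ and $\epsilon>0$. There is a finite set of functions $g$ such that each $\Phi(\alpha,\cdot)$ is within $\epsilon$ of some $\Gamma_g$ on $[-B,B]$.

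Starting from $\theta=0$, apply Lemma \ref{insert} $2n$ times with $z=0$. At step $k$ take $W=g/n$, where $g$ corresponds to $\alpha=k/n$. As long as the stretching $b_k$ satisfies $|b_k|\le B$, we have $D=O(1/n)$ and $E=O(1/n^2)$. The norm in $X^{1+\beta}$ grows by at most $C/n+O(n^{-3/2})$ at each step, with $C$ independent of $M$, so one value of $M$ serves for all steps and all large $n$. Moreover
$$
\big|b_{k+1}'-b_k'-n^{-1}\Phi(k/n,b_k)\big|\le\epsilon/n+O(n^{-3/2}).
$$
This is an Euler scheme for (\ref{homot}). The discrete Gronwall inequality gives $\|b_k-b^{k/n}\|_{C^1}\le C\epsilon+o(1)$ as $n\to\infty$, with $C$ depending only on $b_*$ and $T$. In particular $|b_k|\le B$ persists if $\epsilon$ is small.

Finally, $g_\lambda$ is bounded in $H^{1+\beta}$ and tends weakly to zero. If $\lambda$ is large at each step, then $\|\theta_0\|^2_{H^{1+\beta}}$ grows by $O(n^{-2})$ per step, and its final value is $O(1/n)$.
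\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
By Lemma \ref{presc} there is an admissible $\theta$ with $\|\theta_0\|_{H^{1+\beta}}<\delta/2$ and with $B=b(T)$ as large as we wish. Apply Lemma \ref{insert} with $z=0$ and $W=g$, where $g$ is the multiple of $\chi(x/R)\sin^3x_2$ whose $H^4$ norm is $\delta/2$. As $R\to\infty$ we have $\|g\|_{W^{3,\infty}}\to0$, hence $E\to0$.

Let $\tilde g(x)=g(e^{-2B}x_1,x_2)$ and $\psi(\xi)=\chi(\xi)-\chi(2\xi)$, so that $\psi(0,\pm1)=1$. Fix $R$ so large that $C_2\sqrt{DE}<1$ and
$$
\|\psi(D)\tilde g\|_{L^2}\ge\tfrac12\|\tilde g\|_{L^2}\ge c\delta e^B .
$$
For $\lambda=2^je^{-B}$ we have $w_\lambda(T)=e^{\beta B}\tilde g_{2^j}$. Since $2^j\ell_j\to\infty$,
$$
\liminf_{j\to\infty}2^{j(1+\beta)}\|\Delta_j\tilde\theta(T)\|_{(j)}\ge e^{\beta B}\|\psi(D)\tilde g\|_{L^2}-1\ge c\delta e^{(1+\beta)B}-1 .
$$
Also $\|\tilde\theta(0)\|_{H^{1+\beta}}<\delta$. This proves the first assertion, and Lemma \ref{glue} gives the second.
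\end{proof}

\section{Finite-time blow-up}\label{sec5}

We turn to Theorem \ref{blow}. Given $b\in C^1[0,T]$ with $b(0)=0$, set
\begin{equation}\label{clock}
L=e^{b(T)},\qquad\sigma(t)=L\int_t^Te^{-\mu b},\qquad q=-\frac{db}{d\sigma}=L^{-1}e^{\mu b}b' .
\end{equation}
Thus $\sigma$ is a rescaled time, counted backward from $T$. For a complex number $\kappa$ with $\re\kappa>0$, put
$$
\cB_0(\sigma)=\re e^{-\kappa\sigma},\qquad V(\sigma)=\sigma-\mu\int_0^\sigma\cB_0\ \ge(1-\mu)\sigma .
$$
We say that $b$ is \emph{balanced} if
\begin{equation}\label{bal}
|qV(\sigma)-1+\cB_0(\sigma)|\le\tfrac18\big(1-(1+\sigma)^{-1/2}\big)\quad\text{on }[0,T].
\end{equation}
In that case, with $C$ depending only on $\kappa$ and $\beta$,
\begin{equation}\label{qb}
|q|\le\frac C{1+\sigma},\qquad q\ge\frac3{4\sigma}\quad\text{for }\sigma\ge C .
\end{equation}
So $b$ increases in time while $\sigma\ge C$, and varies by a bounded amount afterwards. For large $L$ it follows that
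\begin{equation}\label{bb}
\begin{gathered}
0\le b\le\log L+C,\qquad|b-\log L|\le C\log(1+\sigma),\\
\sigma\le CTLe^{-\mu b},\qquad\sigma(0)\ge L^{1/C}.
\end{gathered}
\end{equation}

Let $\nu=(1-\mu)/4$. The heart of the proof is that a layer of size $L^{-1/2}$ can raise $b(T)$ by the much larger amount $L^{-\nu}$.

\begin{prop}\label{amp}
There is $\kappa$ with $\re\kappa>0$ such that the following holds for all $T_0,\eta>0$. Let $T\le T_0$, let $b$ be balanced, and let $L$ be large enough in terms of $T_0$ and $\eta$. Then (\ref{inner}) has a solution $W(t)\in\cO$, belonging to $C^1([0,T];H^m)$ for all $m$, with
\begin{equation}\label{cost}
\|W(t)\|_{H^4}\le L^{-1/2}\quad\text{whenever }\sigma(t)\ge(\log L)^2 .
\end{equation}
Moreover, the stretching of the field $\cU_tW$ along one of its trajectories on the axis is $L^{-\nu}\cB(\sigma(t))$, where
\begin{equation}\label{shape}
|\cB'-\cB_0'|\le\eta(1+\sigma)^{-3/2}.
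\end{equation}
\end{prop}

The next lemma allows us to iterate.

\begin{lemma}\label{inv}
There is $\eta_0>0$ with the following property. Let $b$ be balanced, let $0<\delta\le\eta_0$, and suppose that $\cB(0)=1$ and
\begin{equation}\label{shape2}
|\cB-\cB_0|+(1+\sigma)|\cB'-\cB_0'|\le\eta_0(1+\sigma)^{-1/2}.
\end{equation}
Then $\tilde b=b+\delta\cB(\sigma)$ is balanced, $\tilde L=e^\delta L$, and $\tilde\sigma(t)\ge e^{2\nu\delta}\sigma(t)$.
\end{lemma}

The proposition needs an unstable shear flow. For $0\le p\le\infty$ and a real odd Schwartz function $F(y)$, define
$$
\cM_p=(p^2-\partial_y^2)^{-\mu/2},\qquad U=\cM_0F',\qquad\cL_p=U-F'\cM_p ,
$$
with $\cM_\infty=0$. We let $\cL_p$ act on the complex space $H^k_{\rm odd}(\R)$. On the Fourier side, for $\xi,\xi'>0$, the kernel of $F'\cM_p$ is a multiple of
\begin{equation}\label{fk}
\big(\widehat{F'}(\xi-\xi')-\widehat{F'}(\xi+\xi')\big)(p^2+\xi'^2)^{-\mu/2}.
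\end{equation}
The first factor vanishes at $\xi'=0$, so the part $\xi'\le1$ is Hilbert--Schmidt. On $\xi'\ge1$ the multiplier decays and is uniformly continuous in $p$. It follows that $F'\cM_p$ is compact and depends continuously in norm on $p\in[0,\infty]$ and on $F$. The nonreal spectrum of $\cL_p$ therefore consists of isolated eigenvalues. Their generalized eigenfunctions lie in every $H^k$, since $F'\cM_p$ gains $\mu$ derivatives, so this part of the spectrum does not depend on $k$.

\begin{lemma}\label{spec}
There is a continuous nonincreasing function $\gamma\ge0$, positive exactly on a bounded interval $[0,p_c)$, with the following property. Given $\epsilon>0$ and $p_1<p_c$, there is $N$ such that for every $\epsilon'>0$ one can find a real odd $F$ with $\hat F\in C_c^\infty$, $F'(0)=0$ and $\|F\|_{H^6}\le N$, for which:
\begin{enumerate}
\item[(i)] for $0\le p\le\infty$, the spectrum of $i\cL_p$ lies in the strip $|\re z|<\gamma^+(p):=\gamma(p)+\frac{\epsilon}{1+p}+\epsilon'$;
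\item[(ii)] for $p\le p_1$, $i\cL_p$ has an algebraically simple eigenvalue $\omega(p)$ strictly to the right of the rest of its spectrum, and $\re\omega(p)>\max(\gamma(p)-\epsilon,0)$;
\item[(iii)] the eigenfunction $\phi$ for $\omega(0)$ satisfies $\partial_y\cM_0\phi(0)\ne0$.
\end{enumerate}
\end{lemma}

We also use a standard fact about slowly varying equations.

\begin{lemma}\label{slow}
Let $\mathcal A(z)$ be bounded operators on a Hilbert space, depending continuously in norm on a point $z$ of a compact metric space. Let $w'=(\mathcal A(z(\tau))+E(\tau))w$ on an interval starting at $0$, where $\|E\|\le\eta$ and $z(\cdot)$ has Lipschitz constant at most $\eta$.
\begin{enumerate}
\item[(a)] Let $\Gamma$ be continuous, and suppose that each $\mathcal A(z)$ has its spectrum strictly to the left of $\Gamma(z)$. If $\eta$ is small, then $\|w(\tau)\|\le C\|w(0)\|\exp\int_0^\tau\Gamma(z)$.
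\item[(b)] Suppose that each $\mathcal A(z)$ has an algebraically simple eigenvalue strictly to the right of the rest of its spectrum, with spectral projection $\Pi(z)$. Given $R,\epsilon>0$, there is $\tau_*$ such that, for small $\eta$, the condition $\|w(0)\|\le R\|\Pi(z(0))w(0)\|$ implies $\|w-\Pi(z)w\|\le\epsilon\|w\|$ for $\tau\ge\tau_*$.
\end{enumerate}
\end{lemma}

The theorem is proved first, then the proposition, and the three lemmas come last.

\begin{proof}[Proof of Theorem \ref{blow}]
The function $q_*=(1-\cB_0)/V$ is smooth and positive on $[0,\infty)$, and $\bar b(\sigma):=\int_0^\sigma q_*=\log(1+\sigma)+O(1)$. For large $L$, define $b_*$ by
$$
b_*(t)=\log L-\bar b(\sigma),\qquad T-t=L^{\mu-1}\int_0^\sigma e^{-\mu\bar b},\qquad0\le\sigma\le\bar b^{-1}(\log L),
$$
with $T$ chosen so that the largest $\sigma$ corresponds to $t=0$. Then $T\le T_0$ for some $T_0$ independent of $L$, and $b_*$ has $q=q_*$. The left side of (\ref{bal}) equals $|q-q_*|V$, so every $b$ close enough to $b_*$ in $C^1$ is balanced. Fix $\eta\ll\eta_0$ and then a large $L$. Lemma \ref{presc} gives an admissible solution $\theta^0$ with balanced stretching $b_0$ along $z_0=0$.

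Suppose that $\theta^k$ is admissible and has balanced stretching $b_k$ along $z_k$. Let $L_k\ge L_0$ and $\sigma_k$ be as in (\ref{clock}). Take $W$ from Proposition \ref{amp}, and apply Lemma \ref{insert} to $\chi(\cdot/R)W$. As $R\to\infty$, $D$ stays bounded and $E\to0$. Choose $R$ large and then $\lambda$ large, and call the new solution $\theta^{k+1}$. We require $\|v\|_{X^{1+\beta}}\le2^{-k}$.

In the coordinates $y=\lambda A^{-1}(x-z_k)$, the velocity field of $\theta^{k+1}$ is as close as we wish to $\cU_tW$, in $C^1$ on bounded sets and uniformly in time. So $\theta^{k+1}$ has a trajectory $z_{k+1}$ on the axis whose stretching $b_{k+1}$ is as close as we wish to $b_k+L_k^{-\nu}\cB(\sigma_k)$ in $C^1$. Absorb the difference into $\cB$, at the price of doubling $\eta$. Since $\cB(\sigma_k(0))=0$ and $\sigma_k(0)$ is large, integration of (\ref{shape}) gives $|\cB-\cB_0|\le C\eta(1+\sigma)^{-1/2}$. Hence $\cB/\cB(0)$ satisfies (\ref{shape2}). By Lemma \ref{inv}, $b_{k+1}$ is balanced, and
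\begin{equation}\label{step}
\begin{gathered}
\delta_k:=\log(L_{k+1}/L_k)\in[\tfrac12L_k^{-\nu},2L_k^{-\nu}],\\
\sigma_{k+1}\ge e^{2\nu\delta_k}\sigma_k,\qquad|b_{k+1}-b_k|\le C\delta_k\sigma_k^{-1/2}.
\end{gathered}
\end{equation}

It follows that $L_k^\nu\ge ck$. Since $\nu<1/4$, we get $\sum_kL_k^{-1/2}<\infty$. By (\ref{cost}) and (\ref{scale}), the data $\theta^k(0)$ converge in $B^{1+\beta}_{2,1}$ to some $\theta_0$. Taking $\lambda$ large, we may assume that $z_{k+1}(0)$ and the support of the $k$-th layer lie within $2^{-k}$ of $z_k(0)$. Then $\theta_0$ has compact support and is smooth away from $\lim z_k(0)$.

By (\ref{step}), $\sigma_k\ge(L_k/L_j)^{2\nu}\sigma_j$ for $k\ge j$, and therefore
\begin{equation}\label{tail}
\sum_{k\ge j}|b_{k+1}(t)-b_k(t)|\le C\sigma_j(t)^{-1/2}\sum_{k\ge j}\delta_k(L_k/L_j)^{-\nu}\le C\sigma_j(t)^{-1/2}.
\end{equation}
Fix $T'<T$. On $[0,T']$ the functions $b_k$ are uniformly bounded, and $\sigma_k\ge(\log L_k)^2$ for large $k$. By (\ref{cost}) and (\ref{scale}),
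$$
\sup_{[0,T']}\|\theta^{k+1}-\theta^k\|_{X^{1+\beta}}\le C(T')L_k^{-1/2}+2^{-k}
$$
for large $k$. So $\theta^k$ converges in $C([0,T'];X^{1+\beta})$ to the solution $\theta$ with datum $\theta_0$. As noted in Section \ref{sec2}, $\theta\in C([0,T);B^{1+\beta}_{2,1})$.

Finally, define $t_j<T$ by $\sigma_j(t_j)=1$. By (\ref{tail}) and (\ref{bb}),
$$
\int_0^{t_j}\|\nabla u\|_{L^\infty}\,dt\ge\lim_{k\to\infty}b_k(t_j)\ge b_j(t_j)-C\ge\log L_j-C .
$$
The right side tends to infinity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{amp}]
Limits are taken as $L\to\infty$, uniformly over balanced $b$. Constants $C_0$ depend only on the function $\gamma$. Other constants may depend on all fixed parameters, but not on $L$.

\medskip\noindent\emph{Step 1. Parameters.}
Let $\tau_1=40\log L/\gamma(p_c/2)$. Fix $\epsilon>0$ so small that each quantity $C_0\epsilon\tau_1$ below is at most $\frac\nu8\log L$. Choose $p_1\in(p_c/2,p_c)$ with $\gamma(p_1)\le\epsilon$, and take $N$ from Lemma \ref{spec}. Let $p_0>1+p_c$ be large in terms of $N$, as required in Step 5. Then take $F$ from the lemma with $\epsilon'=\epsilon/p_0$, and set
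$$
\kappa=\omega(0)-iU(0).
$$

Put $p=Pe^{-2b}$, where the constant $P$ is chosen so that $p=p_1$ at $\sigma=\tau_1$. Since $d\log p/d\sigma=2q$, (\ref{qb}) shows that $p\,\sigma^{-3/2}$ is nondecreasing for $\sigma\ge C$. Let $\tau_0>\tau_1$ be the value of $\sigma$ at which $p=p_0$. Using also (\ref{bb}), we have $\tau_0<\sigma(0)$ and
\begin{equation}\label{par}
\tau_0\le C_0p_0^{2/3}\tau_1,\qquad P=L^{2+o(1)},\qquad p^{-1}\le L^{o(1)}.
\end{equation}
For $\sigma\le\tau_1$ we have $p\le p_1$ and $p\le C((1+\sigma)/\tau_1)^{3/2}$. Moreover $p\le p_c/2$ for $\sigma\le\tau_1/2$, and $p\ge p_c$ for $\sigma\ge2\tau_1$. Hence
\begin{equation}\label{ints}
\begin{gathered}
I:=\int_0^{\tau_1}\gamma(p)\,d\sigma\ge20\log L,\\
\int_0^{\tau_1}\gamma^+(p)\,d\sigma\le I+2\epsilon\tau_1,\qquad\int_{\tau_1}^{\tau_0}\gamma^+(p)\,d\sigma\le C_0\epsilon\tau_1 .
\end{gathered}
\end{equation}

Until Step 5 we use the forward time $\tau=-\sigma\in[-\tau_0,0]$. Identify $[0,\infty]$ with $[0,1]$ by $p\mapsto p/(1+p)$. For each integer $n\ne0$, the path $|n|p$, parametrized by $|n|\tau$, has speed at most
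\begin{equation}\label{speed}
\frac{2p|q|}{(1+|n|p)^2}\le\frac{C\min(p,1)}{1+\sigma}\le\frac C{\tau_1}\to0 .
\end{equation}
So Lemma \ref{slow} applies uniformly in $n$.

\medskip\noindent\emph{Step 2. The linear propagator.}
Fix a function $a(y_1)$ with $\hat a\in C_c^\infty$ and $0\le a\le a(0)=1$. We work with functions $v(y_1,\vartheta,y_2)$ that are $2\pi$-periodic in $\vartheta$ and odd in $y_2$. Let $\zeta=(\xi_1,n,\xi_2)$ be the dual variable, with $|\zeta|=|\xi_1|+|n|+|\xi_2|$, and set
$$
G(\tau)=\int_\tau^0\gamma^+(p)\,d\tau',\qquad\|v\|_{\tau,r}=\big\|e^{G(\tau)|n|+r|\zeta|}(1+|\zeta|)^4\hat v\big\|_{L^2}.
$$
Let $S(\tau,\tau')$ be the propagator of the system
\begin{equation}\label{modes}
\partial_\tau v_n=in\,a(y_1)\cL_{|n|p}v_n
\end{equation}
for the Fourier modes in $\vartheta$. We claim that there is $\rho>0$, independent of $L$, such that
\begin{equation}\label{prop}
\|S(\tau,\tau')v\|_{\tau,r}\le C\|v\|_{\tau',r}\qquad(\tau'\le\tau,\ 0\le r\le2\rho).
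\end{equation}

Since $(1+|\zeta|)^4\sim1+\xi_1^4+n^4+\xi_2^4$, it suffices to estimate each mode, with its exponential weight, in $H^j\otimes H^k_{\rm odd}$ for $j,k\in\{0,4\}$. The operators $a$ and $\cL_p$ commute, and the spectrum of $a$ is $[0,1]$. By Lemma \ref{spec}(i), the spectrum of $\pm ia\cL_p$ lies strictly to the left of $\gamma^+(p)$. By (\ref{fk}) and the compact support of $\hat a$ and $\hat F$, the Fourier kernel of $a\cL_p$ on $\xi_2,\xi_2'>0$ is bounded and supported in $|\xi-\xi'|\le C$, uniformly in $p$. By Schur's test, conjugation with $e^{r(|\xi_1|+|\xi_2|)}$ changes this operator by $O(r)$ in norm. For small $r$, Lemma \ref{slow}(a) bounds the growth of the $n$-th mode by $C\exp(|n|\int\gamma^+(|n|p)\,d\tau)$. As $\gamma^+$ is nonincreasing, (\ref{prop}) follows. The same argument applies without the factor $a$, and backward in time.

\medskip\noindent\emph{Step 3. The growing mode.}
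Since $F'(0)=0$, the eigenvalue equation shows that the eigenfunction for $\omega(p_1)$ has zero derivative at $y=0$. By approximation, there is an odd $w_1$ with $\hat w_1\in C_c^\infty$, $w_1'(0)=0$ and nonzero spectral projection on this eigenfunction. Let
$$
\partial_\tau w=i\cL_pw\quad\text{on }[-\tau_0,0],\qquad w(-\tau_1)=c_Lw_1,
$$
with $c_L\in\mathbb C\setminus\{0\}$. The condition $\partial_yw(\tau,0)=0$ is preserved, again because $F'(0)=0$.

By Lemma \ref{slow}(b) in $H^4_{\rm odd}$, from a bounded time after $-\tau_1$ onward, the direction of $w$ is as close as we wish to that of the eigenfunction for $\omega(p)$. For those times,
\begin{equation}\label{grow}
\frac d{d\tau}\log\|w\|_{H^4}=\frac{\re\langle i\cL_pw,w\rangle_{H^4}}{\|w\|_{H^4}^2}\ge\max(\gamma(p)-2\epsilon,c)
\end{equation}
with some $c>0$. On bounded intervals of $\tau$ we have $p\to0$, and the direction of $w$ converges to that of $\phi$. Put
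$$
h(\tau)=-ie^{-iU(0)\tau}\,\partial_y\cM_pw(\tau,0).
$$
By Lemma \ref{spec}(iii) we can choose $c_L$ so that $h(0)=\kappa$. Then $\|w(0)\|_{H^4}\le C$, and $h\to\kappa e^{\kappa\tau}$ on bounded intervals. By (\ref{grow}), $|h|\le Ce^{c\tau}$ on $[-\tau_1,0]$ and $|c_L|\le Ce^{-I+2\epsilon\tau_1}$. The backward bound of Step 2 and (\ref{ints}) now give
\begin{equation}\label{seed}
\|e^{2\rho|D|}w(\tau)\|_{H^4}\le Ce^{-I+C_0\epsilon\tau_1}\le L^{-19}\qquad(-\tau_0\le\tau\le-\tau_1).
\end{equation}
Together these estimates imply
\begin{equation}\label{hlim}
\sup_{-\tau_0\le\tau\le0}(1+|\tau|)^{3/2}|h(\tau)-\kappa e^{\kappa\tau}|\to0 .
\end{equation}

\medskip\noindent\emph{Step 4. The nonlinear solution for $\sigma\le\tau_0$.}
We look for
$$
W(t,y)=\frac LP\,\Omega(\tau,y_1,Py_1,y_2),\qquad\Omega=a(y_1)F(y_2)+v .
$$
Let $\cD=\partial_\vartheta+P^{-1}\partial_1$ and $\cM=(-p^2\cD^2-\partial_2^2)^{-\mu/2}$. We have $d\tau=Le^{-\mu b}dt$ and $|A^{-1}\xi|^{-\mu}=e^{-\mu b}(e^{-4b}\xi_1^2+\xi_2^2)^{-\mu/2}$. So (\ref{inner}) holds provided that
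$$
\partial_\tau\Omega=\cQ(\Omega,\Omega),\qquad\cQ(f,g)=\partial_2\cM f\,\cD g-\cD\cM f\,\partial_2g .
$$
The symbols of $\partial_2\cM$ and $p\cD\cM$ are homogeneous of degree $1-\mu$ in $(pk,\xi_2)$, where $k=n+\xi_1/P$. Hence they are H\"older continuous of that order. By (\ref{par}), the symbols of $\partial_2\cM$ and $\cD\cM$ are at most $L^{o(1)}|\zeta|^{1-\mu}$, and they change by at most $L^{o(1)}|\xi_1/P|^{1-\mu}$ when $k$ is replaced by $n$.

With $k$ replaced by $n$ everywhere, $aF$ is a steady state and the linearization around it is (\ref{modes}). The equation for $v$ is therefore (\ref{modes}) with an additional term $f+\mathcal Ev+\cQ(v,v)$, where $\mathcal E$ is linear and
\begin{equation}\label{ck}
\begin{gathered}
\|f\|\le L^{-8\nu+o(1)},\qquad\|\mathcal Ev\|\le L^{-8\nu+o(1)}\|v\|',\\
\|\cQ(v,\tilde v)\|\le L^{o(1)}\big(\|v\|'\|\tilde v\|+\|v\|\|\tilde v\|'\big).
\end{gathered}
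\end{equation}
Here $\|\cdot\|=\|\cdot\|_{\tau,r}$ with $0\le r\le\rho$, and $\|\cdot\|'$ has one more factor $1+|\zeta|$. We used that $P^{\mu-1}=L^{-8\nu+o(1)}$, that the exponential weight is submultiplicative, that $(1+|\zeta|)^{-3}$ is square integrable, and that $aF$ has compact spectrum contained in $n=0$.

Take
$$
v(-\tau_0)=L^{-\nu}a(y_1)\re\big(e^{i\vartheta}w(-\tau_0,y_2)\big),\qquad v_{\rm lin}(\tau)=S(\tau,-\tau_0)v(-\tau_0).
$$
By (\ref{ints}), (\ref{prop}) and (\ref{seed}), $\|v_{\rm lin}\|_{\tau,2\rho}\le CL^{-\nu}e^{C_0\epsilon\tau_1}\le L^{-3\nu/4}$. We solve
\begin{equation}\label{duh}
v=v_{\rm lin}+\int_{-\tau_0}^\tau S(\tau,\tau')\big(f+\mathcal Ev+\cQ(v,v)\big)\,d\tau'
\end{equation}
in a Cauchy--Kovalevskaya norm of the type used in \cite{Ca}:
$$
\|v\|_*=\sup_{\tau,\ r\ge0,\ d>0}\big(\|v\|_{\tau,r}+d^{1/2}\|v\|'_{\tau,r}\big),\qquad d=d(\tau,r)=\frac\rho2\Big(1-\frac\tau{\tau_0}\Big)-r .
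$$
Suppose that $\|g(\tau)\|_{\tau,r}\le d^{-1/2}$ whenever $d>0$. Apply (\ref{prop}) at the radius $r+d(\tau',r)/2$, and then pass to the radius $r$. This gives $\|S(\tau,\tau')g(\tau')\|'_{\tau,r}\le Cd(\tau',r)^{-3/2}$. Integrating, we find $\|\int Sg\,d\tau'\|_*\le C\tau_0=L^{o(1)}$. By (\ref{ck}), the right side of (\ref{duh}) is a contraction on a ball of radius $CL^{-3\nu/4}$. Its fixed point satisfies
\begin{equation}\label{nl}
\|v\|_*\le CL^{-3\nu/4},\qquad\|v-v_{\rm lin}\|_*\le L^{-3\nu/2+o(1)}.
\end{equation}
The norm $\|\cdot\|_*$ controls every derivative pointwise, and $W$ lies in every $H^m$.

Consider the trajectory on the axis that reaches the origin at time $T$. Its coordinate $x=Py_1$ solves $dx/d\tau=-\partial_2\cM\Omega(\tau,x/P,x,0)$. Thus $|x|\le L^{o(1)}$, and (\ref{nl}) gives
$$
x=-U(0)\tau+O(L^{-3\nu/4+o(1)}).
$$
The derivative of the stretching with respect to $\tau$ is $-\cD\partial_2\cM\Omega$ at the same point. The term $aF$ contributes $O(1/P)$ to it. At $y_1=0$ we have $v_{\rm lin}=L^{-\nu}\re(e^{i\vartheta}w)$ exactly. Moving the point to $(0,-U(0)\tau,0)$, replacing $k$ by $n$ and using (\ref{nl}), we obtain
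$$
-L^{-\nu}\cB'(\sigma)=L^{-\nu}\re h(-\sigma)+O(L^{-3\nu/2+o(1)}).
$$
Since $-\cB_0'=\re(\kappa e^{-\kappa\sigma})$, (\ref{hlim}) gives (\ref{shape}) for $\sigma\le\tau_0$.

\medskip\noindent\emph{Step 5. Continuation back to $t=0$.}
Define $t_0$ by $\sigma(t_0)=\tau_0$, and put $Z=W-(L/P)aF$. Then $W(t_0)\in\cO$, and $\|Z(t_0)\|_{H^4}\le CP^4L^{-19}\le L^{-10}$. We solve (\ref{inner}) backward by energy estimates, as in \cite{CCCGW}.

The symbol of $\cU_t$ is at most $e^{\mu b}|\xi|^{1-\mu}$. In the $H^4$ estimate for $Z$, the top transport term integrates to zero, and Sobolev's inequality handles all other terms except $\int\partial^\alpha Z\,\cU_t\partial^\alpha Z\cdot\nabla W$. For this term we change variables to $x=Ay$ and use (\ref{sym}) and (\ref{ker2}). It is at most $\|\partial^\alpha Z\|_{L^2}^2$ times
$$
C\|\nabla(W\circ A^{-1})\|_{L^\infty}^\mu\|\nabla^2(W\circ A^{-1})\|_{L^\infty}^{1-\mu}\le Ce^{\beta b}\|W\|_{H^4}.
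$$
Since $b\ge0$ and $\mu<\beta$, we conclude that
$$
\Big|\frac d{dt}\|Z\|_{H^4}\Big|\le C_Ne^{\beta b}\Big(\frac LP+\|Z\|_{H^4}\Big)\|Z\|_{H^4}+C_Ne^{\mu b}\Big(\frac LP\Big)^2,
$$
where $C_N$ depends on $F$ only through $N$. The same estimates, applied to Friedrichs approximations, give local existence and show that all $H^m$ norms stay finite while the $H^4$ norm does. Now
$$
\frac LP\int_0^{t_0}e^{\beta b}\,dt=\int_{\tau_0}^{\sigma(0)}\frac{d\sigma}p\le\frac{2\tau_0}{p_0}\le C_0p_0^{-1/3}\tau_1 .
$$
We fix $p_0$ so that $2C_N$ times the right side is at most $\nu\log L$. As long as $\|Z\|_{H^4}\le L/P$, Gronwall's inequality yields
$$
\|Z\|_{H^4}\le L^\nu\big(L^{-10}+L^{\mu-2+o(1)}\big)=L^{-1-3\nu+o(1)}=o(L/P).
$$
So $W$ extends to $[0,t_0]$, remains in $\cO$, and satisfies $\|W\|_{H^4}\le CL/P$ there. This proves (\ref{cost}).

On $[0,t_0]$ we have $|\nabla\cU_tW|\le Ce^{\mu b}L/P$. By (\ref{bb}),
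$$
L^{-\nu}|\cB'|\le\frac CPe^{2\mu b}\le\frac CP\Big(\frac L\sigma\Big)^{3/2}L^{\mu/2}=L^{-2\nu+o(1)}\sigma^{-3/2}.
$$
Since $\cB_0'$ decays exponentially, (\ref{shape}) holds for $\sigma\ge\tau_0$ as well.
\end{proof}

\begin{proof}[Proof of Lemma \ref{inv}]
For $0\le\alpha\le\delta$, the quantities (\ref{clock}) associated with $b+\alpha\cB(\sigma)$ are
$$
L_\alpha=e^\alpha L,\qquad\sigma_\alpha=e^\alpha\int_0^\sigma e^{-\mu\alpha\cB},\qquad q_\alpha=(q-\alpha\cB')e^{\alpha(\mu\cB-1)}.
$$
So $d\sigma_\alpha/d\sigma=1+O(\delta)$ and $|q_\alpha|\le C/(1+\sigma_\alpha)$. We may write $\cB(\sigma)=\cB_0(\sigma_\alpha)+E(\sigma_\alpha)$, where $E$ satisfies the bound (\ref{shape2}) for $\cB-\cB_0$, with $C\eta_0$ in place of $\eta_0$. Drop the index $\alpha$, and let a dot denote $\partial_\alpha$ at fixed $t$. Then
$$
\dot\sigma=V-\mu\int_0^\sigma E,\qquad\dot q=-\cB_0'-E'-(V'-\mu E)q .
$$
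For small $\eta_0$ this gives $\dot\sigma\ge2\nu\sigma$. The quantity $Y=qV-1+\cB_0$ satisfies
$$
\dot Y=(\mu Eq-E')V-\mu(qV'+\cB_0')\int_0^\sigma E,\qquad|\dot Y|\le C\eta_0\,\sigma(1+\sigma)^{-3/2}.
$$
The right side of (\ref{bal}) increases at a rate of at least $\frac\nu8\sigma(1+\sigma)^{-3/2}$. So (\ref{bal}) persists if $\eta_0$ is small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{spec}]
Identify odd functions with functions on $(0,\infty)$. If $H_t$ is the Dirichlet heat kernel of the half-line, then $\cM_p$ has the kernel
$$
G_p(y,y')=\frac1{\Gamma(\mu/2)}\int_0^\infty t^{\mu/2-1}e^{-p^2t}H_t(y,y')\,dt .
$$
This kernel is positive, decreases in $p$, and is $O(p^{-2})$ away from the diagonal. We have $G_0=k(y-y')-k(y+y')$ with $k(y)=c|y|^{\mu-1}$. The difference $R_p=G_0-G_p$ increases in $p$ and is jointly continuous, also on the diagonal.

Let $y_2=1$, and choose $y_1\in(0,1)$ such that
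\begin{equation}\label{tune}
k(2y_1)+k(2y_2)=k(y_2-y_1)+k(y_2+y_1).
\end{equation}
This is possible because the left side diverges as $y_1\to0$ and the right side diverges as $y_1\to1$. Put $g_p=G_p(y_1,y_2)$, $r_i=R_p(y_i,y_i)$, $d=k(2y_1)-k(2y_2)$ and
$$
A_p=\begin{pmatrix}d+r_1&g_p\\-g_p&d-r_2\end{pmatrix},\qquad\gamma(p)=\Big(g_p^2-\tfrac14(r_1+r_2)^2\Big)_+^{1/2}.
$$
The eigenvalues of $A_p$ have imaginary parts $\pm\gamma(p)$, and $\gamma$ has the stated properties.

Let $\varrho_1,\varrho_2\ge0$ be smooth functions of integral one, supported within a distance $\delta$ of $y_1$ and $y_2$. First take the odd function $F\in C_c^\infty$ with $F'=\varrho_1-\varrho_2$ on $(0,\infty)$. For a nonreal eigenvalue, every generalized eigenfunction of $\cL_p$ has the form $F'h$ with $h$ smooth. So the nonreal spectrum, with multiplicities, is that of
$$
\mathcal H_ph=Uh-\cM_p(F'h)\qquad\text{on }L^2(\varrho_1)\oplus L^2(\varrho_2).
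$$
The only singular terms of $\mathcal H_p$ are the diagonal blocks
$$
h\mapsto\pm\int k(y-y')\big(h(y)-h(y')\big)\varrho_i(y')\,dy' .
$$
They are self-adjoint and annihilate constants. All the other kernels and multipliers are continuous near the points $y_i$. Freezing them at these points and using (\ref{tune}), we obtain
$$
\mathcal H_p=A_p\oplus D_\delta+o(1)\qquad(\delta\to0)
$$
in operator norm, uniformly for bounded $p$. Here $A_p$ acts on pairs of constants, and $D_\delta$ is self-adjoint on their orthogonal complement.

The resolvent of $A_p\oplus D_\delta$ is bounded uniformly in $\delta$ away from the real axis and the eigenvalues of $A_p$. For small $\delta$ this gives (ii). It also bounds the imaginary parts in the spectrum by $\gamma(p)+\epsilon/(1+p)$ on any given bounded range of $p$. For large $p$, the diagonal blocks of $\mathcal H_p$ are self-adjoint and the other two are $O(p^{-2})$, uniformly in $\delta$. So that bound holds for all $p$. At $p=0$ the normalized eigenvector is close to an eigenvector $(1,\pm i)$ of $A_0$, and
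$$
\partial_y\cM_0(F'h)(0)=-2\int_0^\infty k'F'h\ \longrightarrow\ -2\big(k'(y_1)\mp ik'(y_2)\big)\ne0 .
$$
This gives (iii).

Now fix $\delta$ and let $N=\|F\|_{H^6}+1$. Approximate $F$ in the Schwartz topology by real odd functions whose Fourier transforms lie in $C_c^\infty$ and whose derivatives vanish at $0$. The operators $\cL_p$ converge in norm on $H^4_{\rm odd}$, uniformly in $p\in[0,\infty]$. Upper semicontinuity of the spectrum gives (i) for a close enough approximation. Properties (ii) and (iii) persist because isolated simple eigenvalues and their projections vary continuously.
\end{proof}

\begin{proof}[Proof of Lemma \ref{slow}]
On intervals of any fixed length, the propagator is uniformly close to that of the frozen operator $\mathcal A(z)$ when $\eta$ is small.

(a) By compactness and the Cauchy integral formula, $\|e^{\tau\mathcal A(z)}\|\le Ce^{(\Gamma(z)-c)\tau}$ with $C,c>0$ independent of $z$. Choose $\tau_*$ with $Ce^{-c\tau_*}\le1/2$. For small $\eta$, the true propagator over any interval of length $\tau_*$ has norm at most $\exp\int\Gamma$. Multiplying these bounds proves (a).

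(b) We may assume $R\ge2$ and $\epsilon\le1/2$. The eigenvalue $\omega(z)$ and its projection are continuous, and $e^{\tau(\mathcal A(z)-\omega(z))}\to\Pi(z)$ uniformly in $z$. For large $\tau_*$, the conclusion therefore holds on $[\tau_*,2\tau_*]$ for the frozen equation, with $\epsilon/2$. For small $\eta$ it holds there for the true equation. The conclusion at a given time implies the hypothesis at that time, so we can iterate.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABZ} T. Alazard, N. Burq and C. Zuily, Cauchy theory for the gravity water waves system with non-localized initial data, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 33} (2016), 337--395.

\bibitem{ACEK} D. Ambrose, E. Cozzi, D. Erickson and J. Kelliher, Existence of solutions to fluid equations in H\"older and uniformly local Sobolev spaces, arXiv:2206.05861.

\bibitem{BS} J. Bona and R. Smith, The initial-value problem for the Korteweg--de Vries equation, {\it Philos. Trans. Roy. Soc. London Ser. A} {\bf 278} (1975), 555--601.

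\bibitem{BL} J. Bourgain and D. Li, Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces, {\it Invent. Math.} {\bf 201} (2015), 97--157.

\bibitem{Ca} R. Caflisch, A simplified version of the abstract Cauchy--Kowalewski theorem with weak singularities, {\it Bull. Amer. Math. Soc.} {\bf 23} (1990), 495--500.

\bibitem{CCCGW} D. Chae, P. Constantin, D. C\'ordoba, F. Gancedo and J. Wu, Generalized surface quasi-geostrophic equations with singular velocities, {\it Comm. Pure Appl. Math.} {\bf 65} (2012), 1037--1066.

\bibitem{CDLM} D. C\'ordoba, \'O. Dom\'inguez, J. Lucas-Manch\'on and L. Mart\'inez-Zoroa, Blow-up at finite time for the generalized SQG equations in the Sobolev well-posedness regime, arXiv:2608.17192.

\bibitem{CLM} D. C\'ordoba, J. Lucas-Manch\'on and L. Mart\'inez-Zoroa, Strong ill-posedness and non-existence in Sobolev spaces for generalized-SQG, arXiv:2502.06357.

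\bibitem{CM1} D. C\'ordoba and L. Mart\'inez-Zoroa, Non existence and strong ill-posedness in $C^k$ and Sobolev spaces for SQG, arXiv:2107.07463.

\bibitem{CM2} D. C\'ordoba and L. Mart\'inez-Zoroa, Non-existence and strong ill-posedness in $C^{k,\beta}$ for the generalized surface quasi-geostrophic equation, arXiv:2207.14385.

\bibitem{CMZ} D. C\'ordoba, L. Mart\'inez-Zoroa and F. Zheng, Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\R^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$, arXiv:2308.12197.

\bibitem{Da} M. Dai, Finite-time blowup for 2D unforced IPM, arXiv:2610.06712.

\bibitem{HN} D. Han-Kwan and T. Nguyen, Ill-posedness of the hydrostatic Euler and singular Vlasov equations, {\it Arch. Ration. Mech. Anal.} {\bf 221} (2016), 1317--1344.

\bibitem{HKZ} W. Hu, I. Kukavica and M. Ziane, Sur l'existence locale pour une \'equation de scalaires actifs, {\it C. R. Math. Acad. Sci. Paris} {\bf 353} (2015), 241--245.

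\bibitem{JK} I.-J. Jeong and J. Kim, Strong illposedness for SQG in critical Sobolev spaces, arXiv:2107.07739.

\bibitem{JKM} M. Jolly, A. Kumar and V. Martinez, On local well-posedness of logarithmic inviscid regularizations of generalized SQG equations in borderline Sobolev spaces, arXiv:2105.08203.

\bibitem{KRYZ} A. Kiselev, L. Ryzhik, Y. Yao and A. Zlato\v{s}, Finite time singularity for the modified SQG patch equation, {\it Ann. of Math.} {\bf 184} (2016), 909--948.

\bibitem{MMT} J. Marzuola, J. Metcalfe and D. Tataru, Quasilinear Schr\"odinger equations I: Small data and quadratic interactions, {\it Adv. Math.} {\bf 231} (2012), 1151--1172.

\bibitem{Ra} Z. Radke, Existence of non-decaying solutions to the generalized surface quasi-geostrophic equations, arXiv:2507.09058.

\bibitem{SD} R. Scott and D. Dritschel, Numerical simulation of a self-similar cascade of filament instabilities in the surface quasigeostrophic system, {\it Phys. Rev. Lett.} {\bf 112} (2014), 144505.

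\bibitem{Zh1} F. Zheng, Finite-time blowup of the Euler equation without forcing (an exposition of: OpenAI, Finite time blowup for the Euler equation), arXiv:2610.02509.

\bibitem{Zh2} F. Zheng, Finite-time blowup of the IPM equation from smooth initial data without forcing, arXiv:2610.06544.

\bibitem{Z} A. Zlato\v{s}, Local regularity and finite time singularity for the generalized SQG equation on the half-plane, arXiv:2305.02427.

\end{thebibliography}
\end{document}
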